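\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Finite-time blow-up of classical solutions of fully parabolic chemorepulsion systems with or without logistic source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
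It has been an open question whether a purely repulsive chemical signal can make a diffusing population blow up. This paper shows that it can. We consider
\[
\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+u(a-bu),\\
\tau v_t=\Delta v-\lambda v+\mu u,
\end{cases}
\qquad \chi<0,
\]
on $\R^n$ or on any smooth bounded domain with Neumann boundary conditions. For every $n\ge7$ and every $\tau>0$, we construct smooth nonnegative solutions that blow up in finite time, both for $b=0$ and for all sufficiently small $b>0$. The blow-up point can be prescribed, and the initial functions can be taken arbitrarily close in $L^1\times W^{1,2}$ to any given smooth ones. For $b=0$ the blow-up is of type II and occurs with infinitely many different rates. The singularities are self-similar implosions of a hyperbolic system, for which diffusion is a perturbation. No computer assistance is used.
\end{abstract}

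\tableofcontents

\section{Introduction}

\subsection{Overview}

Keller--Segel systems describe cells that diffuse and drift along the gradient of a chemical. When the cells secrete the chemical and obey logistic kinetics, the basic model is
\begin{equation}\label{main}
\begin{cases}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)+u(a-bu),& x\in\Omega,\\
\tau v_t=\Delta v-\lambda v+\mu u,& x\in\Omega,\\
u(0,x)=u_0(x),\quad v(0,x)=v_0(x),& x\in\Omega.
\end{cases}
\end{equation}
Throughout, $\tau,\mu>0$ and $a,b,\lambda\ge0$. Either $\Omega=\R^n$, or $\Omega\subset\R^n$ is a smooth bounded domain and $u,v$ satisfy homogeneous Neumann conditions. The signal attracts the cells if $\chi>0$ and repels them if $\chi<0$. The main question about \eqref{main} is whether solutions can become unbounded in finite time. We recall some of what is known.

\begin{itemize}
\item Let $\chi$ have either sign and let $b>0$.
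\begin{itemize}
\item Hassan, Shen and Zhang \cite{HSZ} proved that a solution on $\R^n$ is global and bounded if $u$ stays bounded in $L^q$ on unit balls for some $q>\max\{1,n/2\}$. They deduced global boundedness when $|\chi|\mu<C_n^*b$, where $C_n^*=\infty$ for $n\le2$. For large $b$ on bounded domains, see \cite{Win10}. Whether every $b>0$ excludes blow-up is listed as an open question in \cite{HSZ}.
\end{itemize}
\item Let $\chi>0$.
\begin{itemize}
\item For $a=b=0$ and $n\ge3$, finite-time blow-up occurs in a ball for a dense set of radial data \cite{Win13}.
\item Parabolic--elliptic versions of \eqref{main} admit blow-up for small $b>0$ \cite{Fue,LWZ}.
\end{itemize}
\item Let $\chi<0$.
\begin{itemize}
\item In the parabolic--elliptic case $\tau=0$, solutions are global and bounded in every dimension, for every $b>0$ (see \cite[Theorem 1.4]{HSZ}).
\item For $a=b=0$, the functional $\int u\log u+\frac{|\chi|\tau}{2\mu}\int|\nabla v|^2$ is nonincreasing. Cie\'slak, Lauren\c cot and Morales-Rodrigo \cite{CLM} used it on bounded domains to obtain global classical solutions for $n=2$ and global weak solutions for $n=3,4$.
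\item For $n\ge3$ there are perturbative and conditional regularity results \cite{CF,CFHS}. Global classical solvability for large data in dimensions $n\ge3$ is stated as an open problem in \cite{CFHS} and, very recently, in \cite{LLM}.
\end{itemize}
\end{itemize}

To our knowledge, no solution of \eqref{main} with $\chi<0$ was previously known to blow up, in any dimension. This paper answers the global existence question for chemorepulsion in the negative for all $n\ge7$, and shows that weak logistic damping does not change the answer.

\subsection{Definitions and notations}

We write $B_\rho=B(0,\rho)$, $\jy=(1+|y|^2)^{1/2}$, and $A\asymp B$ if $A/B$ lies between two positive constants. A pair $(u_0,v_0)$ is \emph{admissible} if both functions are nonnegative and smooth on $\bar\Omega$, are bounded with all derivatives, and satisfy the Neumann condition when $\Omega$ is bounded. The maximal existence time of the corresponding classical solution is $T_{\max}$.

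Let $\frac2{n+2}<\alpha\le\frac12$, $\beta=\frac1\alpha-1$ and $\kappa\ge0$, so that $1\le\beta<\frac n2$. Our singularities are modelled on solutions of
\begin{equation}\label{profile}
\alpha(2\beta+y\cdot\nabla)U=\nabla\cdot(UP)-\kappa U^2,\qquad
\alpha(\beta+y\cdot\nabla)P=\nabla U,\qquad y\in\R^n.
\end{equation}
For a radial function $U>0$ and a radial vector field $P$, with $r=|y|$ and a dot denoting $r\p_r$, we put
\[
U=r^2S,\qquad P=Wy,\qquad \theta=-\dot S/S,\qquad \omega=\alpha-W.
\]
The linearization of \eqref{profile} acts on pairs $z=(f,p)$ by
\[
Lz=\big(-\alpha(2\beta+y\cdot\nabla)f+\nabla\cdot(fP+Up)-2\kappa Uf,\ \ -\alpha(\beta+y\cdot\nabla)p+\nabla f\big).
\]

\begin{defin}
An \emph{$(\alpha,\kappa)$-profile} is a smooth radial solution of \eqref{profile} on $\R^n$ with the following properties.
\begin{itemize}
\item[(P1)] $U\asymp\jy^{-2\beta}$, and $|\nabla^jU|\le C_j\jy^{-2\beta-j}$, $|\nabla^jP|\le C_j\jy^{-\beta-j}$ for all $j\ge0$.
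\item[(P2)] $\omega(0)>0$, and at every $y\ne0$ where $S\ge\alpha\omega$ one has $\theta>0$, $\omega>0$, $W\ge0$ and $\dot W<\theta\omega$.
\end{itemize}
It is \emph{nondegenerate} if, for some $j$, the equation $Lz=0$ has no nonzero radial solution in $C^j(\R^n)$.
\end{defin}

In the language of gas dynamics, $S>\alpha\omega$ is the subsonic region and $S=\alpha\omega$ is the sonic sphere.

\subsection{Statements of the main results}

The first theorem converts profiles into blow-up solutions.

\begin{tm}\label{thm-general}
Let $\chi<0$, and assume one of the following.
\begin{itemize}
\item[(i)] $b=0$, and there is an $(\alpha,0)$-profile with $\alpha<\frac12$.
\item[(ii)] There is a nondegenerate $(\alpha,\kappa)$-profile with $\alpha=\frac12$ and $\kappa>0$, and $0<b<c_0|\chi|\mu$, where $c_0>0$ is a small constant depending only on the profile and $\tau$.
\end{itemize}
Let $x_0\in\Omega$, $\eps>0$, $1\le q<\frac n{2\beta}$, and let $(u_*,v_*)$ be admissible. Then there is an admissible pair $(u_0,v_0)$ such that the following hold.
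\begin{itemize}
\item[(1)] $(u_0,v_0)=(u_*,v_*)$ outside $B(x_0,\eps)$, and $\|u_0-u_*\|_{L^q}+\|v_0-v_*\|_{W^{1,2q}}<\eps$.
\item[(2)] The solution of \eqref{main} blows up at a time $T=T_{\max}<\eps$. The density $u$ stays bounded outside every neighborhood of $x_0$, and for $x$ near $x_0$ and $0\le t<T$,
\[
u(t,x)\asymp\big(|x-x_0|+(T-t)^\alpha\big)^{-2\beta}.
\]
\end{itemize}
\end{tm}

The second theorem concerns the system without damping. For $a=0$ this is the chemorepulsion system of \cite{CLM}.

\begin{tm}\label{thm-0}
Let $n\ge7$, $\chi<0$ and $b=0$. Then \eqref{main} has solutions with admissible data that blow up in finite time. More precisely, there is a strictly decreasing sequence
\[
\tfrac12>\alpha_j\to\alpha_*:=\frac1{\sqrt{n+3}-1},
\]
depending only on $n$, such that the conclusion of Theorem \ref{thm-general} holds with each $\alpha=\alpha_j$. In particular, $\|u(t,\cdot)\|_\infty\asymp(T-t)^{-2(1-\alpha_j)}$.
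\end{tm}

The third theorem concerns the system with logistic damping.

\begin{tm}\label{thm-b}
Let $n\ge7$. There is $c_0=c_0(n,\tau)>0$ such that, if $\chi<0$ and $0<b<c_0|\chi|\mu$, then \eqref{main} has solutions with admissible data that blow up in finite time. More precisely, the conclusion of Theorem \ref{thm-general} holds with $\alpha=\frac12$, so that $u(t,x)\asymp(T-t+|x-x_0|^2)^{-1}$ near $x_0$.
\end{tm}

\subsection{Remarks}

\begin{rk}
The mechanism is the following. Near the blow-up point, the density of the profile is lower at the center than on a surrounding shell. The shell therefore produces more repellent than the center, and the cells inside it are pushed inward. This requires $v$ to accumulate over time, which is impossible when $\tau=0$.
\end{rk}

\begin{rk}
Taking $(u_*,v_*)=(0,0)$ gives compactly supported data of arbitrarily small mass. One may also take a constant equilibrium. Theorem \ref{thm-b} shows that, for $n\ge7$, the smallness condition on $|\chi|\mu/b$ in \cite[Theorem 1.3]{HSZ} cannot be dropped for $\chi<0$, although it is unnecessary when $\tau=0$. Our solutions stay bounded in $L^q$ on unit balls for all $q<n/2$, so the exponent $n/2$ in \cite[Theorem 1.1]{HSZ} cannot be lowered.
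\end{rk}

\begin{rk}
The strategy of finding a smooth implosion of a hyperbolic system and treating diffusion as a perturbation is due to Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, for compressible fluids. It was developed in \cite{BCG,CGSS,CCSV}. We take from these works the use of high derivatives, with suitable weights, to make the linearized operator dissipative up to a compact term. The topological selection of the data is classical (see \cite{MZ}). Diffusion was treated perturbatively for an attractive parabolic--elliptic system in \cite{LWZ}.

As in \cite{MRRS}, we look for profiles near a parameter value at which two singular points of an ODE collide; see also \cite{KS}. The construction in \cite{MRRS} assumes that a certain constant does not vanish, and this is checked numerically there. Proposition \ref{passage} below needs a weaker hypothesis, which we verify by analytic continuation to an explicit solution.
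\end{rk}

\begin{rk}
The dimensions $3\le n\le6$ remain open. Both profile constructions require $n>6$: in Section 4 to have $\alpha_*<\frac12$, and in Section 5 to have $\kappa_*>0$. We do not claim that the singularities are stable.
\end{rk}

Section 2 collects the tools. Theorem \ref{thm-general} is proved in Section 3. Sections 4 and 5 construct the profiles needed for Theorems \ref{thm-0} and \ref{thm-b}.

\section{Preliminary}

\subsection{Local existence and normalization}

For admissible data, \eqref{main} has a unique maximal nonnegative classical solution. If $T_{\max}<\infty$, then $\|u(t,\cdot)\|_\infty$ is unbounded as $t\to T_{\max}$. This follows from the usual contraction argument (see \cite[Proposition 2.1]{HSZ}, \cite[Lemma 1.1]{Win10}), which works for all $a,b,\lambda\ge0$ and $\chi\in\R$. Together with parabolic regularity, it also gives continuous dependence on the data in every $C^j_{\rm loc}$, on compact time intervals.

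Let $\chi<0$ and $\nu_0>0$. Use $\sqrt{\nu_0}(x-x_0)$, $\nu_0|\chi|\mu u/\tau$ and $\nu_0|\chi|v$ as the new $x$, $u$ and $v$. Then \eqref{main} becomes
\begin{equation}\label{normal}
\begin{cases}
u_t=\nu_0\Delta u+\nabla\cdot(u\nabla v)+au-\kappa u^2,\\
v_t=\nu_0\tau^{-1}\Delta v-\lambda\tau^{-1}v+u,
\end{cases}
\qquad \kappa=\frac{b\tau}{\nu_0|\chi|\mu}.
\end{equation}

\subsection{Weighted Sobolev spaces}

Let $H^k_\gamma$ be the space with norm
\[
\|f\|_{k,\gamma}^2=\sum_{j\le k}\int_{\R^n}\jy^{2(j+\gamma)-n}|\nabla^jf|^2\,dy .
\]
Rescaling each dyadic annulus to unit size and using the ordinary Sobolev inequalities, we get for $k>\frac n2+1$
\begin{gather}
|\nabla^jf(y)|\le C\jy^{-\gamma-j}\|f\|_{k,\gamma}\qquad (j<k-\tfrac n2),\label{sob}\\
\|fg\|_{k,\gamma+\gamma'}+\|\nabla^k(f\nabla g)-f\nabla^{k+1}g\|_{0,\gamma+\gamma'+k+1}\le C\|f\|_{k,\gamma}\|g\|_{k,\gamma'}.\label{prod}
\end{gather}
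In the same way, intermediate derivatives can be interpolated, and $H^k_\gamma\subset H^{k-1}_{\gamma'}$ is compact for $\gamma'<\gamma$.

Let $X_k$, with norm $\|\cdot\|_k$, be the space of pairs $z=(f,p)\in H^k_{2\beta-1/2}\times (H^k_{\beta-1/2})^n$ in which $p$ is a gradient. The set
\[
\cD=\{(f,\nabla g):f,g\in C_c^\infty(\R^n)\}
\]
is dense in $X_k$. To see this, subtract from the potential of $p$ its mean on a large annulus, cut off there, use Poincar\'e's inequality, and mollify.

For $z=(f,p)$ and $\tilde z=(\tilde f,\tilde p)$, put
\[
Dz=(\Delta f,\tau^{-1}\Delta p),\qquad
\cB(\tilde z,z)=(\tilde f\,\nabla\cdot p+\tilde p\cdot\nabla f-\kappa\tilde ff,\ 0).
\]
Since $\beta\ge1$, \eqref{prod} shows that the first component satisfies
\begin{equation}\label{bil}
\|\cB_1(\tilde z,z)\|_{k,2\beta+1}\le C\|\tilde z\|_k\|z\|_{k+1}.
\end{equation}

\subsection{The radial profile equations}

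For radial functions with $U>0$, system \eqref{profile} is equivalent on $r>0$ to
\begin{align}
\alpha\dot W+W&=S(2-\theta),\label{rad1}\\
\dot W+(n+2)W+\theta\omega&=2+\kappa U.\label{rad2}
\end{align}

\begin{lem}\label{far}
If a smooth radial solution of \eqref{profile} on $\R^n$ has $U>0$ and $(S,W,\kappa U)\to0$ as $r\to\infty$, then it satisfies {\rm(P1)}.
\end{lem}

\begin{proof}
As a linear system for $(\dot W,\theta)$, \eqref{rad1}--\eqref{rad2} has determinant $\alpha\omega-S\to\alpha^2$. So for large $r$, both $\dot W$ and $\theta$ are smooth functions of $(S,W,\kappa U)$, and $\theta=\frac2\alpha+O(S+|W|+\kappa U)$. Since $\dot S=-\theta S$ and $\dot U=(2-\theta)U$, the functions $S$ and $U$ decay like powers of $r$. By \eqref{rad1}, so does $W$. Hence $\int^\infty|\theta-\frac2\alpha|\frac{dr}r<\infty$. This gives $S\asymp r^{-2/\alpha}$, and then $W=O(r^{-1/\alpha})$. All $(r\p_r)^j\theta$ are bounded, being smooth functions of $(S,W,\kappa U)$. Thus $(r\p_r)^jS=O(S)$ and, by \eqref{rad1}, $(r\p_r)^jW=O(|W|+S)$.
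\end{proof}

\subsection{Analytic passage through a singular point}

We use the Briot--Bouquet theorem (see \cite{Hil}) in the following form. Suppose that $g$ is holomorphic near $(0,h_0,\eps_0)$, with $g=0$ and $g_h<0$ at this point. Then $xh_x=g(x,h,\eps)$ has a unique solution that is holomorphic near $(x,\eps)=(0,\eps_0)$ and equals $h_0$ there.

At a sonic point we will have $g_h>0$, and most solutions are not smooth. We study this case in complex time.

\begin{lem}\label{contract}
Let $\mathbb D=\{|h-h_0|\le\delta\}\subset\mathbb C$ and $g_0>0$. Suppose that $g(t,h)$ is holomorphic near $\Sigma\times\mathbb D$ and satisfies there
\begin{equation}\label{contr-hyp}
|g_h-g_0|\le g_0/10,\qquad |g(t,h_0)|\le g_0\delta/10.
\end{equation}
Let $|\phi|\le\pi/4$. Along a segment in $\Sigma$ with direction $-e^{i\phi}$ and length $s$, the flow of $h_t=g$ maps $\mathbb D$ into itself with Lipschitz constant at most $e^{-g_0s/2}$. Every ray $t_*+e^{i\phi}[0,\infty)$ in $\Sigma$ carries exactly one solution with values in $\mathbb D$. This solution depends holomorphically on parameters if $g$ does.
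\end{lem}

\begin{proof}
The first assertion follows from $\Re(e^{i\phi}g_h)\ge g_0/2$ and the bound on $g(t,h_0)$. It implies uniqueness on the ray. It also implies that the solutions equal to $h_0$ at $t_*+Ne^{i\phi}$ converge as $N\to\infty$, uniformly in the parameters.
\end{proof}

\begin{lem}\label{rigid}
Let $I$ be an interval, possibly containing its endpoints. For $\eps\in I$ and small $x>0$, let $h(x;\eps)$ be a real solution of $xh_x=g(x,h,\eps)$ that is real analytic in $(x,\eps)$. Suppose that, for each $\eps\in I$, the limit $h_0=h(0+;\eps)$ exists, $g$ is holomorphic near $(0,h_0,\eps)$, and $g=0$, $g_h>0$ at this point. If $h(\cdot;\eps)$ extends holomorphically to $x=0$ for all $\eps$ in some open subinterval, then $h$ extends holomorphically in $(x,\eps)$ to a neighborhood of every point of $\{0\}\times I$.
\end{lem}

\begin{proof}
Fix $\eps_0\in I$ and a small $x_1>0$, and put $t=\log(x/x_1)$. By Lemma \ref{contract}, $h$ extends to a bounded holomorphic function of $(t,\eps)$ for $|\Im t|<-\Re t$ and $\eps$ in a complex disc around $\eps_0$. For a given $\eps$, it extends holomorphically to $x=0$ exactly when $h(t+2\pi i)=h(t)$ wherever both sides are defined. If this identity holds on a real interval of $\eps$, it holds in the whole disc. The singularity along $x=0$ is then removable. The lemma follows since $I$ is connected.
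\end{proof}

\begin{lem}\label{phase}
Let $\Theta\not\equiv0$ be bounded and holomorphic in the half-plane $\Re(e^{-i\pi/4}\zeta)>M$. Then there are $c\ge0$ and real $\zeta_l\to+\infty$ such that $(\Theta'/\Theta)(\zeta_l+\cdot)\to-ce^{-i\pi/4}$ uniformly on bounded sets.
\end{lem}

\begin{proof}
Put $w=w(\zeta)=e^{-i\pi/4}\zeta-M$. Factor $\Theta=B(w)e^{-\Psi(w)}$, where $B$ is a Blaschke product and $\Re\Psi$ is bounded below (see \cite{Gar}). The Herglotz formula gives $\Psi'(w)=c-\int_\R(w-it)^{-2}dm(t)$, with $c\ge0$ and a measure $m\ge0$ satisfying $\int(1+t^2)^{-1}dm<\infty$. So $\Psi'\to c$ as $w\to\infty$ in $|\arg w|\le\pi/3$. It remains to treat
\[
\frac{B'}B=\sum_j\frac{2\Re w_j}{(w-w_j)(w+\bar w_j)},\qquad\text{where}\quad\sum_j\frac{\Re w_j}{1+|w_j|^2}<\infty.
\]
For large real $\zeta$, let
\[
J(\zeta)=\{j:|w_j-w(\zeta)|\le\zeta/4\},\qquad \sigma(\zeta)=\sum_{j\in J(\zeta)}\frac1{1+|w_j-w(\zeta)|}.
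\]
If $j\in J(\zeta)$, then $\zeta/3\le\Re w_j\le|w_j|\le2\zeta$. Integrating term by term,
\[
\int^\infty\frac{\sigma(\zeta)}{\zeta\log\zeta}\,d\zeta\le C\sum_{j\in\bigcup J(\zeta)}\frac1{|w_j|}<\infty.
\]
Hence $\sigma(\zeta_l)\to0$ along some sequence $\zeta_l\to\infty$. Let $\zeta-\zeta_l$ stay bounded. For large $l$, the terms of $B'/B$ with $j\in J(\zeta_l)$ contribute at most $C\sigma(\zeta_l)$. The others contribute at most $C\sum_j\Re w_j/(\zeta_l^2+|w_j|^2)$, which also tends to zero.
\end{proof}

The following proposition is the source of both families of profiles.

\begin{prop}\label{passage}
Let $g(x,h,\eps)$ be real analytic near $(0,h_0,0)$, with $g=0$ and $g_h=g_0>0$ at this point. Let $h(x;\eps)$ be a real solution of
\begin{equation}\label{sn}
x(x+\eps)h_x=g(x,h,\eps)
\end{equation}
that is real analytic near $(0,x_1)\times\{0\}$ for some $x_1>0$, with $h(0+;0)=h_0$. For small $\eps>0$, continue it along the positive axis toward $x=0$. Suppose that there are arbitrarily small $\eps>0$ for which $h(\cdot;\eps)$ does not extend holomorphically to $x=0$. Then, for each small $\delta>0$, there is a sequence $\eps_j\downarrow0$ such that the following hold at $\eps=\eps_j$.
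\begin{itemize}
\item[(1)] $h(\cdot;\eps)$ extends holomorphically to $x=0$.
\item[(2)] Continued along the negative axis, $h$ stays in $[h_0-\delta,h_0+\delta]$ until it reaches $h_0+\delta$ at some point of $(-\eps,0)$.
\item[(3)] $\p_\eps h(\cdot;\eps)$ does not extend meromorphically to $x=0$.
\end{itemize}
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{We compare $h$ with a second solution.} Put
\[
\zeta=1/\eps,\qquad x(t)=\eps/(e^{-\eps t}-1),\qquad\text{so that}\quad e^{\eps t}=x/(x+\eps).
\]
Then \eqref{sn} becomes $h_t=g(x(t),h,\eps)$, and $|x(t)|\le C/|\zeta|+C/\operatorname{dist}(t,2\pi i\zeta\Z)$. So for small $\delta$ there is $R$ such that \eqref{contr-hyp} holds whenever
\begin{equation}\label{good}
|\zeta|\ge R,\qquad\operatorname{dist}(t,2\pi i\zeta\Z)\ge R.
\end{equation}
Fix a real $t_0\le-2R$ with $|h(-1/t_0;0)-h_0|<\delta$. The value $h(t_0)$ is holomorphic in $\zeta$ for large $|\zeta|$, and lies in $\mathbb D$.

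Let $\ell=t_0+e^{i\pi/4}[0,\infty)$. The distance from $2\pi ij\zeta$ to $\ell$ is at least $|2\pi j\Re(e^{-i\pi/4}\zeta)+t_0/\sqrt2|$. Thus \eqref{good} holds on $\ell$ when $\Re(e^{-i\pi/4}\zeta)>M$, with $M$ large. Let $\tilde h$ be the solution on $\ell$ with values in $\mathbb D$. Then
\[
\Theta(\zeta)=h(t_0)-\tilde h(t_0)
\]
is bounded and holomorphic in this half-plane.

\smallskip
\noindent\textbf{Step 2.} \emph{We show that $\Theta\not\equiv0$.} Let $\zeta$ be real and large. By Lemma \ref{contract}, $h$ and $\tilde h$ extend from $t_0$ to the wedge $|\Im t|\le t_0-\Re t$, with values in $\mathbb D$. The line $\ell'=\{\Im t=\pi\zeta\}$ corresponds to $-\eps<x<0$. It meets $\ell$ at $t_1=t_0+\pi\zeta(1+i)$, and it meets the boundary of the wedge at $t_2=t_0+\pi\zeta(i-1)$.

The line $\ell'$ carries exactly one solution with values in $\mathbb D$. This solution is real, because the equation is real on $\ell'$. Continue it from the part of $\ell'$ to the left of $t_1$, in the direction $-e^{i\pi/4}$, down to the real axis. Continue it from the part to the right of $t_1$, in the direction $-e^{-i\pi/4}$, up to $\ell$. Condition \eqref{good} holds in both regions, so we obtain a solution with values in $\mathbb D$ on all of $\ell$. It must be $\tilde h$. The first region contains the part of the wedge with $0\le\Im t\le\pi\zeta$. Hence the extension of $\tilde h$ to the wedge agrees on $\ell'$ with this real solution.

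Suppose that $h(t_2)$ is real. Then $h$ is real on both half-lines $\Im t=0$ and $\Im t=\pi\zeta$ in the wedge. By two reflections it has period $2\pi i\zeta$. It is therefore a bounded single-valued function of $x/(x+\eps)$ near $0$, and (1) holds. If $\Theta\equiv0$, this would happen for all small $\eps>0$, contrary to the hypothesis.

\smallskip
\noindent\textbf{Step 3.} \emph{We show that the difference at $t_2$ winds around zero.} The difference $h-\tilde h$ solves a linear equation, so
\[
d(\zeta):=(h-\tilde h)(t_2)=\Theta(\zeta)e^{\Lambda(\zeta)},\qquad
\Lambda(\zeta)=(i-1)\int_0^{\pi\zeta}\gamma(s,\zeta)\,ds.
\]
Here $\gamma(s,\zeta)$ is the mean of $g_h$ over the segment from $\tilde h$ to $h$ at $t=t_0+(i-1)s$. Condition \eqref{good} holds on this ray for all large $\zeta$ with $|\arg\zeta|<\pi/8$. In that sector $\gamma(s,\cdot)$ is holomorphic and $|\gamma-g_0|\le g_0/10$. For real $\zeta$, Cauchy's estimate on a disc of radius $\zeta/3$ gives $|\p_\zeta\gamma|\le3g_0/(10\zeta)$. Hence
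\[
|\Lambda'-\pi(i-1)g_0|\le\tfrac25\sqrt2\,\pi g_0,\qquad\text{and so}\quad\Im\Lambda'\ge g_0.
\]
Since $\Im(-ce^{-i\pi/4})\ge0$, Lemma \ref{phase} gives arbitrarily long and distant real intervals on which $d\ne0$ and $(\arg d)'\ge g_0/2$. So there are $\zeta_j\to\infty$ with
\[
d(\zeta_j)>0,\qquad\Im d'(\zeta_j)>0.
\]

\noindent\textbf{Step 4.} \emph{We verify (1)--(3) for $\eps_j=1/\zeta_j$.} Since $h(t_2)$ is real, (1) follows from Step 2. On $\ell'$ we have $h>\tilde h\ge h_0-\delta$. By uniqueness on $\ell'$, the solution $h$ must leave $\mathbb D$ as $\Re t$ increases. This proves (2).

For (3), continue $h$ through the upper half of the $x$-plane. The number $x_2=x(t_2)$ is real for all real $\zeta$, and $\Im h(x_2;\eps)=\Im d$ has a simple zero at $\eps_j$. Since $h_x(x_2;\eps_j)$ is real, we get $\Im\p_\eps h(x_2;\eps_j)\ne0$. On $[x_2,0)$, the function $\Im\p_\eps h$ solves a homogeneous linear equation, so it never vanishes. But a meromorphic function near $0$ that is real for $x>0$ is also real for $x<0$.
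\end{proof}

\section{A unified method for finite-time blow-up}

Throughout this section, $(U,P)$ is a fixed $(\alpha,\kappa)$-profile.

\subsection{Fundamental propositions}

Perturbations $z=(f,p)$ of the profile will solve equations of the form
\begin{equation}\label{pert}
z_s=Lz+\cB(\tilde z,z)+\nu Dz+H,
\end{equation}
where $\nu=\nu(s)\ge0$ and $H=(H_1,H_2)$. By \eqref{profile} and (P1),
\begin{equation}\label{logU}
2\beta+y\cdot\nabla\log U=O(\jy^{-2}).
\end{equation}
Divide the first component of \eqref{pert} by $U$ and use \eqref{sob}, \eqref{bil} and \eqref{logU}. If $k\ge n+3$, $\|\tilde z\|_k\le1$ and $\nu\le1$, this gives
\begin{equation}\label{pointwise}
\big|(\p_s+\alpha y\cdot\nabla)(f/U)\big|\le C\jy^{-1}\|z\|_k+|H_1|/U.
\end{equation}

We first use (P2) to construct two weights.

\begin{lem}\label{weights}
There are smooth radial functions $\varrho_1,\varrho_2$, with $(\varrho_1,\varrho_2)=(1,0)$ near $r=0$ and $(\varrho_1,\varrho_2)=(1/r,0)$ for large $r$, such that the matrix
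\[
\begin{pmatrix}\varrho_1\omega+\varrho_2-\max\{\dot W,0\}&m_{12}\\ m_{12}&\varrho_1\alpha-\varrho_2\end{pmatrix},
\qquad m_{12}=\frac{(\theta-2\varrho_1)S-\varrho_2W}{2\sqrt S},
\]
is continuous and positive definite on $\R^n$.
\end{lem}

\begin{proof}
The condition is open and convex in $(\varrho_1,\varrho_2)$. By a partition of unity, it suffices to satisfy it near $0$, near $\infty$, and at each single $r$.

With $(\varrho_1,\varrho_2)=(1,0)$ we have $m_{12}=-U_r/(2\sqrt U)$, so the matrix tends to $\operatorname{diag}(\omega(0),\alpha)$ as $r\to0$. With $(1/r,0)$, the matrix is $\frac\alpha rI+O(r^{-2})$ for large $r$, by (P1). At a point where $S<\alpha\omega$, take $\varrho_2=0$ and $\varrho_1$ large.

At a point where $S\ge\alpha\omega$, first take $\varrho_1=\theta S/(2S+\alpha W)$ and $\varrho_2=\alpha\varrho_1$. Then $m_{12}=0$, the second diagonal entry is zero, and
\[
\varrho_1\omega+\varrho_2=\theta\omega+\frac{\theta W(S-\alpha\omega)}{2S+\alpha W}\ge\theta\omega>\max\{\dot W,0\}.
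\]
Now decrease $\varrho_2$ slightly and adjust $\varrho_1$ to keep $m_{12}=0$. Since $W\ge0$, this does not decrease $\varrho_1$, and both diagonal entries become positive.
\end{proof}

The next estimate is uniform as the diffusion vanishes.

\begin{prop}\label{energy}
There is $k_0\ge n+3$ such that for each $k\ge k_0$ there are $\eta\in(0,\frac14)$ and $C,R>0$ with the following property. Suppose that $0\le\nu\le\eta$ and that $\varphi=\tilde f/U$ satisfies
\begin{equation}\label{small}
\|\tilde z\|_k+\|\varphi\|_\infty+\|(\p_s+\alpha y\cdot\nabla)\varphi\|_\infty\le\eta.
\end{equation}
Then there is a quadratic form $\cE$, depending on $\varphi$, with $C^{-1}\|z\|_k^2\le\cE[z]\le C\|z\|_k^2$, such that solutions of \eqref{pert} satisfy
\begin{equation}\label{energy-eq}
\frac d{ds}\cE[z]\le-\frac\alpha4\cE[z]+C\|z\|_{L^2(B_R)}^2+C\|H\|_k^2.
\end{equation}
This applies to smooth solutions in $\cD$ whose supports are locally bounded in $s$. It also applies to smooth solutions $z\in X_k$ when all terms are independent of $s$.
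\end{prop}

\begin{proof}
Write $F=\nabla^kf$, $G=\nabla^kp$ and $\Gamma=\nabla^{k-1}p$. These tensors are symmetric because $p$ is a gradient. Let $G_j=\p_j\Gamma$, and let $F_r$, $G_r$ denote the contractions of $F$, $G$ with $y/r$. Define $\Phi$ by $\Phi(0)=1$ and $\dot\Phi=(1-\varrho_1)\Phi$, so that $\Phi\asymp\jy$. Put $w=\Phi^{2k}\jy^{2\beta-1-n}$ and
\[
E=\int w\Big(\frac{|F|^2}{U+\tilde f}+|G|^2\Big),\qquad
J=\int\frac{\varrho_2w}U\,F\cdot\Gamma,\qquad
\cE=E-2kJ+A_0\|z\|_0^2.
\]
Once $k$ is fixed, interpolation allows us to choose $A_0\ge1$ with $2k|J|\le\frac14(E+A_0\|z\|_0^2)$. Then $\cE\asymp\|z\|_k^2$. Let $\cR$ denote any quantity bounded by $C_k\|z\|_k\|\jy^{-1}z\|_{k-1}$.

\smallskip
\noindent\textbf{Step 1.} \emph{We treat the case $\tilde z=0$, $\nu=0$, $H=0$.} For a $k$-tuple of indices $I=(i_1,\dots,i_k)$, let $I_l$ be $I$ without $i_l$. Summing over $j$ in the first equation, we have
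\begin{align*}
\p_sF_I={}&-\alpha(k+2\beta)F_I-\omega\,y\cdot\nabla F_I+U\p_jG_{jI}
+\sum_{l=1}^k\big(\p_{i_l}P_j\,F_{jI_l}+\p_{i_l}U\,G_{jjI_l}\big)\\
&+(\nabla\cdot P-2\kappa U)F_I+\p_jU\,G_{jI}+\cdots,\\
\p_sG_{jI}={}&-\alpha(k+\beta)G_{jI}-\alpha y\cdot\nabla G_{jI}+\p_jF_I.
\end{align*}
The omitted terms contain at most $k-1$ derivatives of $z$, and by (P1) they contribute $\cR$ to $dE/ds$.

Put $\hat F=F/\sqrt U$. Since $\p_iP_j=W\delta_{ij}+\dot Wy_iy_j/r^2$, the first part of the sum over $l$ contributes $k\int w(W|\hat F|^2+\dot W|\hat F_r|^2)$ to $\frac12dE/ds$. In the second part, two integrations by parts exchange the indices $i_l$ and $j$. Its contribution is $k\int w\frac{2-\theta}rF\cdot G_r+\cR$. The terms $U\p_jG_j$ and $\p_jF$ together give $-\int w_r\,F\cdot G_r$. We integrate the transport terms by parts, using \eqref{logU} and
\[
\dot w/w=2k(1-\varrho_1)+2\beta-1-n+O(\jy^{-2}).
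\]
The result is
\begin{align*}
\frac12\frac{dE}{ds}={}&-k\int w\Big(\varrho_1\omega|\hat F|^2-\dot W|\hat F_r|^2+\varrho_1\alpha|G|^2+(\theta-2\varrho_1)\sqrt S\,\hat F\cdot G_r\Big)\\
&+\int w\Big(-\frac\alpha2+O(\jy^{-2})\Big)\big(|\hat F|^2+|G|^2\big)+\cR,
\end{align*}
where the constant in $O(\jy^{-2})$ does not depend on $k$.

Next, $\Gamma_s=-\alpha y\cdot\nabla\Gamma+F-\alpha(k-1+\beta)\Gamma$, and $\varrho_2$ has compact support. One integration by parts gives
\[
\frac{dJ}{ds}=\int\varrho_2w\Big(|\hat F|^2-|G|^2-\frac W{\sqrt S}\hat F\cdot G_r\Big)+\cR.
\]
In $\frac12\frac d{ds}(E-2kJ)$, the expression multiplied by $-kw$ is therefore at least
\[
\big(\varrho_1\omega+\varrho_2-\max\{\dot W,0\}\big)|\hat F|^2+(\varrho_1\alpha-\varrho_2)|G|^2-2|m_{12}||\hat F||G|.
\]
By Lemma \ref{weights}, this is nonnegative everywhere and uniformly positive definite on bounded sets. The term $O(\jy^{-2})$ exceeds $\alpha/4$ only on a fixed ball. So for $k\ge k_0$, with $k_0$ large,
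\[
\frac d{ds}(E-2kJ)\le-\frac\alpha2E+\cR.
\]
Likewise $\frac d{ds}\|z\|_0^2=-\alpha\|z\|_0^2+\cR$. Hence $d\cE/ds\le-\frac{2\alpha}5\cE+\cR$.

\smallskip
\noindent\textbf{Step 2.} \emph{We treat the general case.} Constants may now depend on $k$. By \eqref{prod}, the term $\cB(\tilde z,z)$ adds $\tilde f\p_jG_j+\tilde p\cdot\nabla F$ to the equation for $F$, up to terms contributing $O(\eta)\|z\|_k^2$. The coefficient of $\p_jG_j$ is now $U+\tilde f$, which matches the weight in $E$. So the highest-order terms cancel exactly as before.

By \eqref{sob} and \eqref{small}, the quantities $\tilde p$, $\nabla\tilde p$, $\varphi$, $\nabla\varphi$ and $(\p_s+\omega y\cdot\nabla)\varphi$ are $O(\eta)$, and $\nabla\log\frac w{U+\tilde f}$ is bounded. Hence the transport by $\tilde p$ and the factor $1+\varphi$ change $dE/ds$ by $O(\eta)\|z\|_k^2$. The same bound holds for the new terms in $dJ/ds$, after one derivative is moved to $\Gamma$, and for those in $\frac d{ds}\|z\|_0^2$.

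Let $\mathcal I=\int w\big(|\nabla F|^2/(U+\tilde f)+\tau^{-1}|\nabla G|^2\big)$. After integration by parts, diffusion contributes to $d\cE/ds$ at most
\[
-2\nu\mathcal I+C\nu\|z\|_k\mathcal I^{1/2}+C\nu\|z\|_k^2\le C\nu\|z\|_k^2.
\]
The forcing contributes at most $C\|z\|_k\|H\|_k$. Finally, interpolation gives $\|\jy^{-1}z\|_{k-1}\le\eta\|z\|_k+C\|z\|_{L^2(B_R)}$ for suitable $C$ and $R$. Taking $\eta$ small proves \eqref{energy-eq}.

For a stationary $z\in X_k$, multiply the weights by $\psi(y/N)^2$, where $\psi\in C_c^\infty$ equals $1$ on $B_1$. The additional terms, after the same absorption into $\mathcal I$, are controlled by the part of $\|z\|_k^2$ coming from $|y|\ge N$. Then let $N\to\infty$.
\end{proof}

It follows that $L$ has only finitely many unstable directions.

\begin{prop}\label{linear}
Let $k\ge k_0$. The closure of $L|_\cD$ generates a strongly continuous semigroup on $X_k$, and its domain contains $X_{k+1}$. Its spectrum in $\{\Re\zeta>-\alpha/8\}$ consists of isolated eigenvalues of finite multiplicity. There are arbitrarily small numbers $0<\delta''<\delta<\delta'$, with a corresponding finite-rank projection $\Pi$ commuting with $e^{sL}$ and an inner product on its range, such that
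\[
\|e^{sL}(1-\Pi)\|\le Ce^{-\delta's},\qquad\langle L\xi,\xi\rangle\ge-\delta''|\xi|^2\quad(\xi\in\operatorname{ran}\Pi).
\]
\end{prop}

\begin{proof}
The system $z_s=Lz$ is symmetric hyperbolic after its first equation is divided by $U$, and its speeds are $O(\jy)$. So data in $\cD$ give smooth compactly supported solutions. They remain in $\cD$, since $p=\nabla g$ with $g_s=-\alpha(\beta-1+y\cdot\nabla)g+f$. By \eqref{energy-eq}, the solution operators extend to a strongly continuous semigroup with core $\cD$. The domain contains $X_{k+1}$ because $L:X_{k+1}\to X_k$ is bounded.

Give $X_k$ the inner product defined by $\cE$ with $\varphi=0$. There is a compact operator $\mathcal K$ with $C\|z\|^2_{L^2(B_R)}=2\langle\mathcal Kz,z\rangle$. Then \eqref{energy-eq} gives $\|e^{s(L-\mathcal K)}\|\le e^{-\alpha s/8}$. By Duhamel's formula, $e^{sL}-e^{s(L-\mathcal K)}$ is compact. So the essential growth bound of $e^{sL}$ is at most $-\alpha/8$.

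By \cite[Sections IV.2 and V.3]{EN}, each half-plane $\Re\zeta\ge-\delta$ with $\delta<\alpha/8$ then contains only finitely many spectral points. They are eigenvalues of finite multiplicity, and the growth bound on the complementary spectral subspace is less than $-\delta$. Choose $\delta$ so that no eigenvalue has real part $-\delta$, and let $\Pi$ be the spectral projection for this half-plane. The inner product comes from a suitably scaled Jordan basis.
\end{proof}

When $\alpha=\frac12$, diffusion does not decay in self-similar variables, so the profile has to be corrected.

\begin{prop}\label{viscous}
Let $\alpha=\frac12$, let the profile be nondegenerate, and let $l$ be a sufficiently large integer. For every small $\nu>0$, there is a smooth radial $z^\nu=(f^\nu,p^\nu)\in X_l$ with
\[
Lz^\nu+\cB(z^\nu,z^\nu)+\nu Dz^\nu+\nu D(U,P)=0
\]
and $\|z^\nu\|_l+\|f^\nu/U\|_\infty+\|y\cdot\nabla(f^\nu/U)\|_\infty\le C\nu$.
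\end{prop}

\begin{proof}
All functions in this proof are radial. For $t\in[0,1]$, consider
\begin{equation}\label{homotopy}
Lz+t\cB(z,z)+\nu Dz+t\nu D(U,P)=0,\qquad\|z\|_l\le\eta_1.
\end{equation}
Solutions are smooth by elliptic regularity. By \eqref{pointwise}, $|y\cdot\nabla(f/U)|\le C\jy^{-1}(\|z\|_l+\nu)$. Integrating from $r=1$ gives $\|f/U\|_\infty\le C(\|z\|_l+\nu)$. For small $\eta_1$ and $\nu$, Proposition \ref{energy} therefore applies with $\tilde z=tz$, and
\[
\|z\|_l\le C(\|z\|_{l-2}+\nu).
\]
By nondegeneracy and Proposition \ref{linear}, $L$ is invertible on the radial subspace of $X_{l-2}$. Hence
\[
\|z\|_{l-2}\le C\|Lz\|_{l-2}\le C(\eta_1+\nu)\|z\|_l+C\nu.
\]
Fix $\eta_1$ small. For small $\nu$, every solution of \eqref{homotopy} then satisfies the asserted bounds, and in particular $\|z\|_l<\eta_1$.

To prove existence, write $L=L_0+L_1$ with $L_0z=-\frac12\big((2+y\cdot\nabla)f,(1+y\cdot\nabla)p\big)$. Then
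\[
(e^{sL_0}z)(y)=(e^{-s}f,e^{-s/2}p)(e^{-s/2}y),\qquad e^{s(L_0+\nu D)}=e^{sL_0}e^{\nu(1-e^{-s})D}.
\]
For $\gamma>0$ and $N\ge1$ we have $\|f(\cdot/N)\|_{l,\gamma}\le CN^\gamma\|f\|_{l,\gamma}$. This follows by a change of variables, using \eqref{sob} near the origin for derivatives of order less than $\frac n2-\gamma$. So $e^{sL_0}$ has norm at most $Ce^{-s/4}$ on $X_l$.

Let $X'$ be the space of radial pairs in $H^{l-1}_3\times(H^{l-1}_2)^n$. For $0<\sigma\le1$, the heat operator $e^{\sigma D}$ maps $X'$ into $H^l_2\times(H^l_1)^n$ with norm at most $C\sigma^{-1/2}$. It is also locally smoothing, so it is compact from $X'$ to $X_l$. Therefore
\[
\mathcal A=-(L_0+\nu D)^{-1}=\int_0^\infty e^{s(L_0+\nu D)}ds
\]
is compact from $X'$ to $X_l$. By (P1) and \eqref{bil}, the maps
\[
z\mapsto\mathcal A\big(L_1z+t\cB(z,z)+t\nu D(U,P)\big)
\]
form a compact homotopy on the ball $\|z\|_l\le\eta_1$. Their fixed points solve \eqref{homotopy}, so none lies on the boundary. At $t=0$ the map is linear, so the Leray--Schauder degree is $\pm1$. Hence there is a fixed point at $t=1$.
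\end{proof}

\subsection{Proof of Theorem \ref{thm-general}}

We work with \eqref{normal}. In case (i), take $\nu_0=1$ and $\delta_0=1-2\alpha$. In case (ii), take $\nu_0=b\tau/(\kappa|\chi|\mu)$ and $\delta_0=1$; a small $c_0$ then means a small $\nu_0$.

Fix a large $k\ge k_0$ and put $K=k+2$. Take $\delta<\min\{\delta_0,\alpha/8\}$ and $\Pi$ from Proposition \ref{linear} in $X_k$. Take $\eta$ from Proposition \ref{energy} in $X_K$. Let $z^\sharp=0$ in case (i), and $z^\sharp=z^{\nu_0}\in X_{K+1}$ in case (ii). Put $(U^\sharp,P^\sharp)=(U,P)+z^\sharp$. For small $T>0$, use the variables
\[
s=-\log(T-t),\qquad y=x/(T-t)^\alpha,\qquad s_0=-\log T.
\]

\noindent\textbf{Step 1.} \emph{We define a self-similar background.} Let
\[
\bar u=(T-t)^{-2\alpha\beta}U^\sharp(y),\qquad\nabla\bar v=(T-t)^{-\alpha\beta}P^\sharp(y).
\]
In case (i), \eqref{profile} says that $\bar u_t=\nabla\cdot(\bar u\nabla\bar v)$ and $\nabla\bar v_t=\nabla\bar u$. We choose the potential so that $\bar v_t=\bar u$.

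In case (ii), integrating the second equation of Proposition \ref{viscous} gives
\[
\tfrac12y\cdot P^\sharp=U^\sharp+\nu_0\tau^{-1}\nabla\cdot P^\sharp-c=-c+O(\jy^{-3/2}),\qquad c=U(0)+O(\nu_0)>0.
\]
Let $\nabla V=P^\sharp$ and $\bar v=V(y)-c\log(T-t)$. Then $(\bar u,\bar v)$ solves \eqref{normal} with $a=\lambda=0$, and $\bar v=-c\log(T-t+|x|^2)+O(1)$.

In both cases, after adding a constant to $\bar v$, we have for $0<|x|\le2$ and $T-2\le t<T$
\begin{equation}\label{back}
\bar u\asymp\big(|x|+(T-t)^\alpha\big)^{-2\beta},\qquad|\nabla\bar v|\le C|x|^{-\beta},\qquad1\le\bar v\le C|x|^{1-\beta}\log\frac4{|x|}.
\end{equation}
All derivatives of $\bar u$ and $\bar v$ are bounded on compact subsets of $B_2\setminus\{0\}$, for $T-1\le t<T$. This follows from (P1) in case (i) and from interior parabolic regularity in case (ii). None of these bounds depends on $T$.

\smallskip
\noindent\textbf{Step 2.} \emph{We choose a family of initial functions.} Fix $\rho<\frac14$ with $\bar B_{4\rho}\subset\Omega$. Take standard cutoffs $\psi\in C_c^\infty(B_{2\rho})$ and $\psi_1\in C_c^\infty(B_{4\rho})$, equal to $1$ on $B_\rho$ and $B_{3\rho}$ respectively. Since $\cD$ is dense, there is a linear map $\iota:\operatorname{ran}\Pi\to\cD$ with $\Pi\iota=\mathrm{id}$. For $\xi\in\operatorname{ran}\Pi$ with $|\xi|\le1$, write $(f_0,\nabla g_0)=T^\delta\iota\xi$ and put
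\begin{align*}
u_0&=\psi_1\bar u(0,\cdot)+(1-\psi_1)u_*+T^{-2\alpha\beta}f_0(x/T^\alpha),\\
v_0&=\psi_1\bar v(0,\cdot)+(1-\psi_1)v_*+T^{2\alpha-1}g_0(x/T^\alpha).
\end{align*}
The last terms are supported in $|x|\le CT^\alpha$. There $\bar u(0,\cdot)\ge cT^{-2\alpha\beta}$ and $\bar v(0,\cdot)\ge cT^{2\alpha-1}$; in case (i), the latter follows from $\bar v(0,\cdot)\ge\int_{-T}^0\bar u\,dt$. So $(u_0,v_0)$ is admissible for small $T$. By \eqref{back},
\[
\|u_0-u_*\|_{L^q}^q+\|v_0-v_*\|_{W^{1,2q}}^{2q}\le C\int_{B_{4\rho}}|x|^{-2\beta q}\Big(\log\frac4{|x|}\Big)^{2q}dx,
\]
with $C$ independent of $\rho$. Since $2\beta q<n$, conclusion (1) holds if $\rho$ is small.

Let $(u,v)$ be the solution with these data. Define $z=(f,p)\in\cD$ by
\[
f(s,y)=(T-t)^{2\alpha\beta}\psi(u-\bar u),\qquad p(s,y)=(T-t)^{\alpha\beta}\nabla_x\big(\psi(v-\bar v)\big).
\]
Then $z(s_0)=e^{-\delta s_0}\iota\xi$. With $\nu(s)=\nu_0e^{-(1-2\alpha)s}$, define $H$ by
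\begin{equation}\label{zeq}
z_s=Lz+\cB(z^\sharp+z,z)+\nu Dz+\cB(z,z^\sharp)+H.
\end{equation}
For $|x|<\rho$, substitution in \eqref{normal} gives
\begin{equation}\label{Hin}
H=e^{-s}\big(a(U^\sharp+f),\,-\lambda\tau^{-1}(P^\sharp+p)\big)+
\begin{cases}\nu(s)D(U,P)&\text{in case (i)},\\0&\text{in case (ii)}.\end{cases}
\end{equation}
For $|x|\ge\rho$,
\begin{equation}\label{Hout}
H=e^{-s}\big((T-t)^{2\alpha\beta}h_1,\,(T-t)^{\alpha\beta}\nabla_xh_2\big),
\end{equation}
where $h_1,h_2$ vanish for $|x|\ge2\rho$ and are polynomials in $\psi,u,v,\bar u,\bar v$ and their derivatives.

\smallskip
\noindent\textbf{Step 3.} \emph{We set up a bootstrap and estimate the solution away from the origin.} Let $A$ be a constant to be chosen. Suppose that, on an interval starting at $s_0$,
\begin{gather}
|\Pi z|\le e^{-\delta s},\label{B1}\\
\|z\|_K\le Ae^{-\delta s},\qquad\|f/U\|_\infty\le\eta/2,\qquad\|u-u_0\|_{L^\infty(\Omega\setminus B_{\rho/2})}\le1.\label{B2}
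\end{gather}
These bounds control $\|u\|_\infty$ for finite $s$, so the solution continues as long as they hold. We always take $T$ so small that $Ae^{-\delta s_0}\le1$. Constants $C_*$ may depend on all the data of the problem and on $\rho$, but not on $T$, $\xi$ or the interval.

By \eqref{back} and \eqref{B2}, both $u$ and $v_0$ are at most $C_*(1+|x|^{-2\beta})$. Since $2\beta<n$, the Gaussian upper bound for the (Neumann) heat kernel gives $v\le C_*$ outside $B_{\rho/8}$. We now apply local parabolic estimates \cite{LSU,Lie}, up to $t=0$, on successively smaller sets. The $W^{2,1}$ estimates with a large exponent bound $\nabla v$ outside $B_{\rho/4}$. There $u$ solves a linear equation in divergence form with bounded coefficients. So $u$ is uniformly H\"older continuous in $(t,x)$ outside $B_{\rho/3}$, up to $\p\Omega$. In particular, for some $c>0$ and all small $T$,
\[
\|u-u_0\|_{L^\infty(\Omega\setminus B_{\rho/2})}\le C_*T^c\le\tfrac12.
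\]
Repeated interior Schauder estimates bound all derivatives of $u$ and $v$ on $\rho\le|x|\le2\rho$. Therefore \eqref{Hin} and \eqref{Hout} give
\begin{equation}\label{Hest}
\|H\|_K+\|H_1/U\|_\infty\le C_*e^{-\delta_0s}.
\end{equation}

\noindent\textbf{Step 4.} \emph{We improve the other two bounds in \eqref{B2}.} By \eqref{pointwise}, \eqref{bil} and \eqref{Hest},
\[
|(\p_s+\alpha y\cdot\nabla)(f/U)|\le C_*(1+A)e^{-\delta s}.
\]
Integration along the curves $y=e^{\alpha s}y_0$ gives $\|f/U\|_\infty\le C_*(1+A)T^\delta\le\eta/4$ for small $T$. Together with Proposition \ref{viscous}, this also shows that $\tilde z=z^\sharp+z$ satisfies \eqref{small} in $X_K$ and that $\nu\le\eta$, provided $T$ and, in case (ii), $\nu_0$ are small.

Write \eqref{zeq} as $z_s=Lz+\mathcal N$. By \eqref{bil}, \eqref{B2} and \eqref{Hest},
\[
\|\mathcal N\|_k+\|\cB(z,z^\sharp)+H\|_K\le\eta_2e^{-\delta s},
\]
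where
\[
\eta_2=CA\big(\|z^\sharp\|_{K+1}+\nu(s_0)+AT^\delta\big)+C_*T^{\delta_0-\delta}.
\]
Suppose that $\eta_2\le1$. Duhamel's formula for $(1-\Pi)z$, Proposition \ref{linear} and \eqref{B1} give $\|z\|_k\le C_1e^{-\delta s}$. Insert this in \eqref{energy-eq} for $X_K$. Since $2\delta<\alpha/4$, we get $\|z\|_K\le C_2e^{-\delta s}$. The constants $C,C_1,C_2$ depend only on the profile and $\tau$, and we may assume that $\|\iota\xi\|_K\le C_2$.

Now fix $A=2C_2$. In case (ii), choose $c_0$ so small that $CA(\|z^\sharp\|_{K+1}+\nu_0)$ is small. This choice depends only on the profile and $\tau$. Then take $T$ small. In this way $\eta_2$ is as small as we wish, and all three bounds in \eqref{B2} are improved by a factor of two. Thus \eqref{B2} holds as long as \eqref{B1} does.

\smallskip
\noindent\textbf{Step 5.} \emph{We select $\xi$.} If equality holds in \eqref{B1}, then
\[
\frac12\frac d{ds}\big(e^{2\delta s}|\Pi z|^2\big)\ge\delta-\delta''-C\eta_2>0.
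\]
Suppose that for every $\xi$ there is a first time $s_*(\xi)<\infty$ at which equality holds. By this transversality and continuous dependence, $s_*$ is continuous. Moreover $s_*(\xi)=s_0$ when $|\xi|=1$. So $\xi\mapsto e^{\delta s_*}\Pi z(s_*)$ retracts the closed unit ball onto its boundary, contrary to Brouwer's theorem. (If $\Pi=0$, equality never holds.)

Hence, for some $\xi$, the solution exists on $[0,T)$ and satisfies \eqref{B2} throughout. Then $u\asymp\bar u$ on $B_\rho$, and $u$ is bounded outside $B_{\rho/2}$. By \eqref{back}, $T_{\max}=T$ and conclusion (2) holds. \qed

\section{Finite-time blow-up without logistic damping}

\begin{proof}[Proof of Theorem \ref{thm-0}]
By Theorem \ref{thm-general}, it suffices to construct $(\alpha_j,0)$-profiles with $\alpha_j\downarrow\alpha_*$. Note that $\alpha_*=(1+\sqrt{n+3})/(n+2)$ is the positive root of $(n+2)\alpha^2-2\alpha-1$, and that $\frac4{n+2}<\alpha_*<\frac12$ for $n\ge7$. We study the ODE for all $\alpha\in[\alpha_*,1]$.

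\smallskip
\noindent\textbf{Step 1.} \emph{We reduce to a scalar equation.} Put
\[
m=\alpha(n+2)-1>3,\qquad S_0=\frac1{n+2},\qquad S_1=\frac{\alpha^2(m-2)}{m-2\alpha}.
\]
Then
\[
\eps:=S_1-S_0=\frac{m\big((n+2)\alpha^2-2\alpha-1\big)}{(n+2)(m-2\alpha)}
\]
has a simple zero at $\alpha_*$ and is positive for $\alpha>\alpha_*$. Eliminating $\dot W$ from \eqref{rad1}--\eqref{rad2}, with $\kappa=0$, gives
\begin{equation}\label{omega}
\omega=\frac{S(2-\theta)+\alpha(m-2)}{m-\alpha\theta},\qquad\text{that is,}\qquad
S-\alpha\omega=\frac{(m-2\alpha)(S-S_1)}{m-\alpha\theta}.
\end{equation}
Equation \eqref{rad1} reads $\alpha\dot\omega=\alpha-\omega-S(2-\theta)$. Substituting \eqref{omega} and $\dot S=-\theta S$ turns it into $(S-\alpha\omega)\dot\theta=-F$, where
\[
F(S,\theta)=2-\alpha\theta-S(2-\theta)(n+2-2\theta).
\]
With $S$ as the independent variable, this is
\begin{equation}\label{theta}
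(m-2\alpha)\,\theta S(S-S_1)\frac{d\theta}{dS}=(m-\alpha\theta)F(S,\theta).
\end{equation}
Conversely, a solution of \eqref{theta} with $0<\theta<m/\alpha$ gives a solution of \eqref{rad1}--\eqref{rad2} through \eqref{omega} and $dr/r=-dS/(\theta S)$.

\smallskip
\noindent\textbf{Step 2.} \emph{We follow the regular solution from $r=0$ to the sonic point.} With $\sigma=1/S$, \eqref{theta} becomes
\begin{equation}\label{theta-q}
(m-2\alpha)\theta(1-S_1\sigma)\,\sigma\theta_\sigma=(m-\alpha\theta)\big[(2-\theta)(n+2-2\theta)-\sigma(2-\alpha\theta)\big].
\end{equation}
The Briot--Bouquet theorem gives a solution $\theta=2-\frac{2(1-\alpha)}n\sigma+O(\sigma^2)$, analytic in $(\sigma,\alpha)$. From $\dot\sigma=\theta\sigma$, we see that $\sigma$ is an analytic function of $r^2$ with a simple zero at $0$. So $U=r^2/\sigma$ and $W$ are smooth near $y=0$, with $U(0)>0$. By \eqref{omega}, $\omega(0)>0$.

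Let $\alpha<1$. The function $\theta\mapsto\frac{2-\alpha\theta}{(2-\theta)(n+2-2\theta)}$ maps $[0,2)$ onto $[S_0,\infty)$ and has positive derivative. Let $\vartheta(S)$ be its inverse. For $S\ge S_0$ and $0\le\theta<2$, the sign of $F$ is that of $\theta-\vartheta(S)$. Along our solution $F\to4(1-\alpha)/n$ as $S\to\infty$. So for large $S$,
\begin{equation}\label{trap}
\vartheta(S)<\theta(S)<2.
\end{equation}
This persists as $S$ decreases to $S_1$. Indeed, $d\theta/dS>0$ in the region \eqref{trap}, while $d\theta/dS=0<\vartheta'$ on its lower boundary. Moreover $\theta(S_1+)=\vartheta(S_1)$, since otherwise $d\theta/dS\ge c/(S-S_1)$ would not be integrable. Finally, $F_\theta>0$ at $(S_1,\vartheta(S_1))$.

For $\alpha=1$, the solution is $\theta\equiv2$, and $S_1=1$, $F_\theta(1,2)=n-3>0$. So Lemma \ref{rigid} applies to $\theta$, with $x=S-S_1$ and the parameter $\alpha\in(\alpha_*,1]$.

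\smallskip
\noindent\textbf{Step 3.} \emph{We show that there is no interval of $\alpha$ on which $\theta$ is always holomorphic at $S_1$.} Otherwise, by Lemma \ref{rigid}, $\phi=\p_\alpha\theta|_{\alpha=1}$ would be holomorphic at $\sigma=1$. By \eqref{theta-q},
\[
2\sigma(1-\sigma)\phi_\sigma=-(n-2)\phi+\sigma(2+\phi).
\]
So $\phi=\sum_{j\ge1}\phi_j\sigma^j$, with $\phi_1=2/n$ and $(2j+n-2)\phi_j=(2j-1)\phi_{j-1}$ for $j\ge2$. The coefficients are positive and the radius of convergence is $1$. By Pringsheim's theorem $\sigma=1$ is a singular point, a contradiction.

\smallskip
\noindent\textbf{Step 4.} \emph{We pass through the sonic point.} Near $\alpha_*$, use $\eps$ as the parameter. Put $x=S-S_1$ and $\theta=(S-S_0)h=(x+\eps)h$. Since
\[
F=-2(n+2)(S-S_0)+\theta\big(S(n+6-2\theta)-\alpha\big),
\]
equation \eqref{theta} takes the form \eqref{sn}, with
\[
g=\frac{m-\alpha\theta}{(m-2\alpha)S}\Big(S(n+6-2\theta)-\alpha-\frac{2(n+2)}h\Big)-xh.
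\]
At $x=\eps=0$, we have $g=0$ and $g_h>0$ for $h=h_0:=2(n+2)/((n+6)S_0-\alpha_*)$. This number equals $\vartheta'(S_0)$ at $\alpha=\alpha_*$.

For $\eps=0$, Step 2 gives $\liminf h\ge h_0$ and $xh=\theta\to0$ as $x\to0+$. Hence $x^2h_x=c(h_0^{-1}-h^{-1})+o(1)$ with $c>0$. Since $x^{-2}$ is not integrable at $0$, this forces $h\to h_0$. By Step 3, all hypotheses of Proposition \ref{passage} hold.

We obtain $\alpha_j\downarrow\alpha_*$ for which $\theta$ continues analytically through $S_1$. It stays positive and small down to a point $S_2\in(S_0,S_1)$ where, for large $j$,
\[
\theta_2:=\theta(S_2)=(h_0+\delta)(S_2-S_0)>\vartheta(S_2).
\]

\noindent\textbf{Step 5.} \emph{We continue to $r=\infty$ and check (P1) and (P2).} Fix such an $\alpha=\alpha_j<\frac12$. For $S\le S_2$ and $t=-\log S$,
\[
\frac{d\theta}{dt}=\frac{(m-\alpha\theta)F}{(m-2\alpha)\theta(S_1-S)}.
\]
Here $F(S,\theta_2)\ge F(S_2,\theta_2)>0$, and $\theta\equiv m/\alpha$ is a solution. So our solution exists for all $0<S\le S_2$ and satisfies $\theta_2\le\theta<m/\alpha$. Since $F=2-\alpha\theta+O(S)$ and $m>2$, it tends to $2/\alpha$ as $S\to0$. Thus $r$ ranges over $(0,\infty)$, and $W\to0$ by \eqref{omega}. Lemma \ref{far} gives (P1).

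By \eqref{omega}, $S\ge\alpha\omega$ exactly when $S\ge S_1$. There $0<\theta<2$ and $\omega>0$. Also $W>0$, because $r^{1/\alpha}W$ vanishes at $0$ and increases by \eqref{rad1}. Since $F\ge0$ and $\alpha(n+2)\ge4$,
\[
S(2-\theta)\le\frac{2-\alpha\theta}{n+2-2\theta}\le\frac2{n+2}.
\]
Multiplying \eqref{rad1} by $n+2$ and subtracting \eqref{rad2}, we get
\[
m\dot W-\theta\omega=(n+2)S(2-\theta)-2\le0.
\]
Hence $\dot W\le\theta\omega/m<\theta\omega$, and (P2) holds.
\end{proof}

\section{Finite-time blow-up with logistic damping}

\begin{proof}[Proof of Theorem \ref{thm-b}]
By Theorem \ref{thm-general}, it suffices to construct one nondegenerate $(\frac12,\kappa)$-profile with $\kappa>0$.

\smallskip
\noindent\textbf{Step 1.} \emph{We reduce to a scalar equation.} Let $\alpha=\frac12$, $\sigma=r^2$ and $c=2(n-2)$, and normalize $U(0)=1$. Equation \eqref{rad1} integrates to $W=2(U-1)/\sigma$. Then $S-\alpha\omega=(8U-4-\sigma)/(4\sigma)$, and \eqref{rad2} becomes
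\begin{equation}\label{Ueq}
(\sigma+4-8U)U_\sigma=U\Big(\frac{c(U-1)}\sigma-1-\kappa U\Big).
\end{equation}
Put $\kappa_1=1+\kappa$ and $U=1+\kappa_1Y$. This gives
\begin{equation}\label{Yeq}
(\sigma-4-8\kappa_1Y)Y_\sigma=(1+\kappa_1Y)\Big(\frac{cY}\sigma-1-\kappa Y\Big),
\end{equation}
which we study for $\kappa\ge-1$. The Briot--Bouquet theorem, applied to $Y/\sigma$, gives a solution $Y=\sigma/(c+4)+O(\sigma^2)$ that is analytic in $(\sigma,\kappa)$.

Define
\[
Q(Y)=\frac{cY}{1+\kappa Y}-4-8\kappa_1Y=\frac{-8\kappa\kappa_1Y^2+(c-8-12\kappa)Y-4}{1+\kappa Y}.
\]
Since $n\ge7$, we have $c>8$. So there is a unique $\kappa_*>0$ with $c-8-12\kappa_*=\sqrt{128\kappa_*(1+\kappa_*)}$. For $-1\le\kappa\le\kappa_*$, the smallest positive zero of $Q$ is
\[
Y_1=\frac8{c-8-12\kappa+\sqrt{(c-8-12\kappa)^2-128\kappa\kappa_1}}.
\]
We have $1+\kappa Y>0$ on $[0,Y_1]$ and $Q<0$ on $[0,Y_1)$. If $\kappa<\kappa_*$, then $Q'(Y_1)>0$. For $0<\kappa<\kappa_*$ there is a second zero $Y_2>Y_1$, and the two merge at $\kappa_*$.

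Use $Y$ as the independent variable and write $\sigma=4+8\kappa_1Y+hQ(Y)$. Then \eqref{Yeq} becomes
\begin{equation}\label{heq}
\frac{d\sigma}{dY}=\frac{\sigma h}{(1+\kappa_1Y)(1+\kappa Y)(1-h)},\qquad
Qh_Y=\mathcal H(Y,h):=\frac{d\sigma}{dY}-8\kappa_1-Q'h,
\end{equation}
where $d\sigma/dY$ in the definition of $\mathcal H$ stands for the first expression.

\smallskip
\noindent\textbf{Step 2.} \emph{We follow the regular solution to the sonic point.} For small $Y>0$ we have $\frac{cY}{1+\kappa Y}<\sigma<4+8\kappa_1Y$, that is, $0<h<1$. Let $-1<\kappa\le\kappa_*$. Then $\mathcal H<0$ at $h=0$, and $\mathcal H\to+\infty$ as $h\to1$. Since $Q<0$, the solution stays in $0<h<1$ up to $Y_1$. The function $\mathcal H(Y_1,\cdot)$ is strictly convex. So it has a unique zero $h_0\in(0,1)$, and $\mathcal H_h>0$ there. Since $1/Q$ is not integrable at $Y_1$, we get $h\to h_0$.

For $\kappa=-1$, the solution is $Y=\sigma/(c+4)$, and $h=1-Y$. The strictly convex function $\mathcal H(Y_1,\cdot)$ vanishes at $0$ and at $h_0=1-Y_1\in(0,1)$, so again $\mathcal H_h(Y_1,h_0)>0$. Hence Lemma \ref{rigid} applies to $h$, with $x=Y_1-Y$ and the parameter $\kappa\in[-1,\kappa_*)$.

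\smallskip
\noindent\textbf{Step 3.} \emph{We show that there is no interval of $\kappa$ on which $h$ is always holomorphic at $Y_1$.} Otherwise, by Lemma \ref{rigid} and the inverse function theorem, $Y$ would be holomorphic in $(\sigma,\kappa)$ near $(4,-1)$. By \eqref{Yeq}, $\phi=\p_\kappa Y|_{\kappa=-1}$ solves
\[
(\sigma-4)\phi_\sigma-\Big(\frac c\sigma+1\Big)\phi=\frac{\sigma^2-c\sigma}{(c+4)^2}.
\]
Write $(c+4)^2\phi=\sum_{j\ge1}\phi_j\sigma^j$. Then
\[
\phi_1=0,\quad\phi_2=\frac c{c+8},\quad\phi_3=\frac{-8}{(c+8)(c+12)},\quad\phi_{j+1}=\frac{j-1}{4j+4+c}\,\phi_j\quad(j\ge3).
\]
So $\phi_j<0$ for $j\ge3$, and the radius of convergence is $4$. By Pringsheim's theorem $\sigma=4$ is singular, a contradiction.

\smallskip
\noindent\textbf{Step 4.} \emph{We pass through the sonic point and continue to $r=\infty$.} Near $\kappa_*$, put $\eps=Y_2-Y_1$. The discriminant of the numerator of $Q$ has a simple zero at $\kappa_*$, so $\kappa$ and $Y_1$ are analytic in $\eps$ near $0$. Since $-Q=8\kappa\kappa_1x(x+\eps)/(1+\kappa Y)$, equation \eqref{heq} has the form \eqref{sn} with $g=(1+\kappa Y)\mathcal H/(8\kappa\kappa_1)$. By Steps 2 and 3, Proposition \ref{passage} applies, with $h_0$ taken at $\kappa_*$. Fix $\eps=\eps_j$ with $j$ large, and the corresponding $\kappa\in(0,\kappa_*)$.

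The function $h$ is analytic across $Y_1$, and $d\sigma/dY>0$. So $U$ is analytic across $\sigma_1=4+8\kappa_1Y_1$. Further on, $h$ reaches $h_0+\delta$ inside $(Y_1,Y_2)$. Since $\eps$ is small, $\mathcal H$ has a positive lower bound for $Y_1\le Y\le Y_2$ and $h_0+\delta\le h<1$. Also $Q>0$ on $(Y_1,Y_2)$, and $1/Q$ is not integrable at $Y_2$. Therefore $h$ reaches $1$ before $Y$ reaches $Y_2$.

At that point $\sigma+4>8U$, so \eqref{Ueq} is regular, and $U_\sigma=0$. While $\sigma+4>8U$ and $U>0$, the sign of $U_\sigma$ is that of $c(U-1)-\sigma(1+\kappa U)$. At any of its zeros, this quantity has derivative $-(1+\kappa U)<0$. So from now on $U$ decreases and $\sigma+4>8U$ persists. Also $U$ stays positive, since $U\equiv0$ is a solution. Thus the solution exists for all $\sigma$. By \eqref{Ueq}, $\limsup_{\sigma\to\infty}\sigma U_\sigma/U\le-1$, so $U\to0$. Lemma \ref{far} gives (P1).

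\smallskip
\noindent\textbf{Step 5.} \emph{We check (P2).} The region $S\ge\alpha\omega$ is $\sigma\le\sigma_1$. There $U\ge1$, so $W\ge0$. Put $R=U/(\sigma+4)$. We claim that $R_\sigma<0$ on $[0,\sigma_1]$.

At $\sigma=0$, we have $U_\sigma=\kappa_1/(c+4)<\frac14=R$, since $12\kappa<c$. This also gives $\omega(0)=\frac12-2U_\sigma(0)>0$. At $\sigma_1$, we have $d\sigma/dY=8\kappa_1+hQ'(Y_1)>8\kappa_1$, so
\begin{equation}\label{slope}
0<U_\sigma(\sigma_1)<\tfrac18=R(\sigma_1).
\end{equation}
In between, \eqref{Ueq} gives
\[
(8U-4-\sigma)\frac{R_\sigma}R=\Xi(\sigma,R):=2-(c+8)R+\kappa R(\sigma+4)+\frac{c(1-4R)}\sigma.
\]
Suppose that $R_\sigma$ has a first zero $\sigma_2\in(0,\sigma_1)$, and let $R_2=R(\sigma_2)\in(\frac18,\frac14)$. Then $\Xi(\sigma_2,R_2)=0$ and $\Xi_\sigma(\sigma_2,R_2)\ge0$. As $\Xi(\cdot,R_2)$ is convex, $\Xi(\sigma_1,R_2)\ge0$. But $\Xi(\sigma_1,\cdot)$ is affine, positive at $0$ and zero at $\frac18$. So $\Xi(\sigma_1,R_2)<0$, and this contradiction proves the claim.

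It follows that $\omega/S=\frac1{2R}-2$ increases from $0$ with positive derivative. This means $\omega>0$ and $\dot W<\theta\omega$. Finally, $\theta=2-2\sigma U_\sigma/U>2-2\sigma/(\sigma+4)>0$.

\smallskip
\noindent\textbf{Step 6.} \emph{We prove nondegeneracy.} Let $z=(f,p)$ be a radial $C^j$ solution of $Lz=0$. The second equation integrates to $y\cdot p=2(f-f(0))$. The first then becomes a linear first-order equation for $f(\sigma)$, with an inhomogeneous term proportional to $f(0)$. Its homogeneous part is the linearization of \eqref{Ueq}.

The leading coefficient $\sigma+4-8U$ vanishes only at $\sigma_1$, and the zero is simple by \eqref{slope}. So near $\sigma_1$,
\[
(\sigma-\sigma_1)f_\sigma=A(\sigma)f+B(\sigma),
\]
with $A$ and $B$ analytic. On either side of $\sigma_1$, a solution is the sum of an analytic function and a multiple of $|\sigma-\sigma_1|^{A(\sigma_1)}$ times a nonvanishing analytic function. When $A(\sigma_1)$ is a nonnegative integer, there may also be a logarithmic term of the same order. If $j>|A(\sigma_1)|+1$, a $C^j$ solution is therefore analytic at $\sigma_1$.

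Near $\sigma=0$, the nonzero homogeneous solutions behave like $\sigma^{-c/4}$. So on $\sigma<\sigma_1$, a bounded solution is determined by $f(0)$, and we can identify it. For $N>0$, the pair $\big(NU(y/\sqrt N),\sqrt NP(y/\sqrt N)\big)$ solves \eqref{profile} with $\kappa/N$ in place of $\kappa$. Apply this scaling to the solution of Step 1 with parameter $N\kappa$, and differentiate at $N=1$. This gives a solution of $Lz=0$ whose first component equals $1$ at the origin. Hence
\[
f=f(0)\big(U-\sigma U_\sigma+\kappa\,\p_\kappa U\big)\qquad\text{for }\sigma<\sigma_1.
\]

Suppose that $f(0)\ne0$. Then $\p_\kappa U$ extends analytically to $\sigma_1$. Differentiate the identity
\[
U\big(4+8\kappa_1Y+hQ(Y);\kappa\big)=1+\kappa_1Y,\qquad Y=Y_1-x,
\]
with respect to $\eps$ at fixed $x>0$. Since $U_\sigma(\sigma_1)\ne0$, we find that $Q\,\p_\eps h$ extends analytically to $x=0$. This contradicts Proposition \ref{passage}(3).

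So $f(0)=0$, and $f=0$ for $\sigma<\sigma_1$. By analyticity at $\sigma_1$ and uniqueness for the regular equation beyond it, $f\equiv0$. Then $p\equiv0$ as well. The profile is nondegenerate, and the proof is complete.
\end{proof}

\end{document}
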